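\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage[round]{natbib}

\newcommand{\cP}{\mathcal{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Selection and Estimation for Quantum Graphical Models of Unbounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the estimation of a $k$-local Hamiltonian on $p$ qubits from copies of its Gibbs state, when the interaction graph is unknown and may be complete. We assume only a bound $\lambda$ on the width, which is the inverse temperature times the total strength of the interactions at any one qubit. We show that all coefficients can be estimated to accuracy $\epsilon$ from $p^{O(k)}\lambda^{O(\lambda)}\epsilon^{-2}$ copies, by a quantum algorithm whose running time is polynomial in that number. Hamiltonian learning therefore takes polynomial time at every fixed temperature without any bound on the degree. The dependence on $\lambda$ is optimal up to a logarithmic factor in the exponent. We also show that, for fixed $\lambda$ and $\epsilon$, the interactions of highest order can be recovered from $O(\log p)$ copies, using single-qubit measurements and classical polynomial time. Both estimators rest on a non-commutative version of the conditional likelihood score used in neighbourhood selection.
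\end{abstract}

\textbf{Keywords:} conditional likelihood; Gibbs state; Hamiltonian learning; long-range interaction; neighbourhood selection; structure learning.

\section{Introduction}\label{intro}

This paper concerns the recovery of the interactions among $p$ qubits from observations made in thermal equilibrium. The qubits are the nodes of a graph, and two nodes are joined if some term of the Hamiltonian $H$ acts on both. We receive $n$ independent copies of the Gibbs state $e^{-\beta H}/\tr(e^{-\beta H})$, where $\beta$ is the inverse temperature, and wish to estimate the coefficients of $H$. When $H$ is diagonal, this is the estimation of a binary Markov random field.

The diagonal case is well understood. The partition function can be avoided by regressing each node on the others under an $\ell_1$ penalty or constraint \citep{besag1974,meinshausen2006,ravikumar2010}. \citet{chen2014} carried this approach over to nodes of different types, and showed that one correctly specified conditional distribution is enough to recover the neighbourhood of its node. For binary data, no incoherence condition is needed \citep{vuffray2016}, and neither is a bound on the degree. It suffices that the width, the largest $\ell_1$-norm of the coefficients at a node, be bounded \citep{klivans2017,wu2019}.

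A quantum state has no conditional distributions, and the theory has been correspondingly narrower. \citet{anshu2021} proved a polynomial bound on the sample size for lattices, and \citet{haah2024} gave an optimal algorithm at high temperature. \citet{bakshi2024} found the first polynomial-time algorithm for every fixed temperature. Its exponent of $1/\epsilon$ grows with $\beta$, and was reduced to $O(\beta^2)$ by \citet{narayanan2024}. \citet{chen2025} showed that on lattices about $e^{\mathrm{poly}(\beta)}\epsilon^{-2}\log p$ copies suffice. Most recently, \citet{yang2026} obtained a sample size of about $e^{O(\beta)}\epsilon^{-2}\log p$, with an exponent that depends on the degree, and listed the case of an unknown graph as open. All of these results concern a given graph of bounded degree. Without such a graph, the state can be estimated from polynomially many copies \citep{bluhm2025}, but this gives neither the coefficients nor an efficient algorithm.

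To our knowledge, it has remained open whether bounded width alone allows a quantum Hamiltonian to be learned in polynomial time at every temperature. We prove that it does. Theorem~\ref{thm1} gives an estimator whose cost is $\lambda^{O(\lambda)}$ times a polynomial in $p$ and $1/\epsilon$, and the degree of the polynomial does not depend on the temperature. Theorem~\ref{thm2} shows that a sample size logarithmic in $p$ is enough to find the strong edges of a pairwise model, however many weak edges there are.

Our starting point is the idea behind \citet{chen2014}: replace the joint likelihood by local estimating equations that are free of the partition function, and control the $\ell_1$-norm at each node. Our equations say that the state is stationary under a local quantum Gibbs sampler of the kind constructed by \citet{ckg2023} and \citet{ding2025}. Stationarity is also the test used by \citet{yang2026}, and filtered local operators were used for learning by \citet{chen2025}. The main new step is an inequality that measures commutators in the unknown state, rather than in operator norm. Combined with a doubly exponential frequency filter, it shows that the estimating equations point towards the truth, with quadratic strength, from every parameter of bounded width.

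\section{A Model for Quantum Data}\label{model}

\subsection{Gibbs States of Bounded Width}

A Pauli string $P$ is a tensor product of $p$ matrices from $\{I,\sigma^x,\sigma^y,\sigma^z\}$. Its support $\supp(P)$ is the set of nodes at which it is not $I$, and its size $|P|$ is the number of such nodes. Fix $k\ge2$, let $\cP$ be the set of all strings with $1\le|P|\le k$, and let $m=|\cP|\le(3p)^k$. For $\theta\in\mathbb{R}^{\cP}$, define
\[
H_\theta=\sum_{P\in\cP}\theta_PP,\qquad w(H_\theta)=\max_j\sum_{P:\,j\in\supp(P)}|\theta_P|,\qquad
\Theta_\lambda=\{\theta:w(H_\theta)\le\lambda\}.
\]
We call $w$ the width. The inverse temperature is absorbed into the coefficients. The true parameter is $\theta^*$, and the data are copies of
\[
\rho=\exp(-H_{\theta^*})/\tr\exp(-H_{\theta^*}).
\]

\begin{assumption}\label{width}
There is a known $\lambda\ge2$ such that $\theta^*\in\Theta_\lambda$.
\end{assumption}

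This is our only assumption, and it is in force throughout.

\begin{example}\label{ex:ising}
If $k=2$ and only $\sigma^z$ appears, then $\rho$ is an Ising model and $w$ is the width of \citet{klivans2017}. If only some of the nodes are restricted to $\sigma^z$, we obtain a mixed model with classical and quantum nodes.
\end{example}

\begin{example}
Suppose that the qubits lie on a lattice of dimension $D$, and that pairs at distance $r$ interact with strength $O(r^{-\alpha})$, where $\alpha>D$. The graph is complete, but the width is $O(\beta)$.
\end{example}

\begin{example}
In a mean-field model, each string of size $j$ has a coefficient of order $p^{1-j}$. The width is again $O(\beta)$, and remains so if arbitrary interactions on a graph of bounded degree are added.
\end{example}

We write $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms, and a dagger for the adjoint. The letters $c$ and $C$ denote positive constants that depend only on $k$ and may change from line to line.

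\subsection{Conditional Scores}\label{scores}

Fix a candidate $\theta\in\Theta_\lambda$. Let $K$ be the map $B\mapsto[H_\theta,B]$, which is self-adjoint for the Frobenius inner product. For complex $z$, put
\[
B_z=e^{zK}B=e^{zH_\theta}Be^{-zH_\theta}.
\]
Let $\Lambda=4^{k+1}k\lambda$. Given a tuning parameter $\kappa\in(0,1/2]$, define the filter
\begin{equation}\label{filter}
f(\nu)=\exp(-\kappa e^{\nu/\Lambda})-\exp(-\kappa^{-1}e^{\nu/\Lambda}).
\end{equation}

\begin{definition}
For $P\in\cP$, let
\[
L=f(K)P,\qquad M=L_{1/2},\qquad W=L^\dagger L+MM^\dagger,\qquad Y=\tanh(K/4)W.
\]
The conditional score of $P$ in a Hermitian direction $X$ is
\begin{equation}\label{score}
g_P(\theta;X)=\re\tr\left\{\rho\left([X,L^\dagger]L+[X,M]M^\dagger-\tfrac12[X,Y]\right)\right\}.
\end{equation}
\end{definition}

The score is linear in $X$ and in $\rho$, and does not involve a partition function. To explain its name, take the Ising model of Example~\ref{ex:ising}, diagonal $H_\theta$ and $X$, and $P=\sigma^x_j$. Let $x^j$ be the configuration $x$ with node $j$ flipped, and let $\nu=H_\theta(x^j)-H_\theta(x)$. Then
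\[
g_P(\theta;X)=E\left[r(\nu)\{X(x)-X(x^j)\}\right],\qquad r(\nu)=f(\nu)^2+e^{-\nu}f(-\nu)^2 .
\]
With $1/(1+e^\nu)$ in place of $r(\nu)$, this is the derivative of the negative conditional log-likelihood of node $j$. The ratio $r(\nu)(1+e^\nu)$ is even in $\nu$, so it depends only on the other nodes. Thus \eqref{score} extends a weighted form of the logistic regression score used for Bernoulli nodes by \citet{chen2014}.

From now on, $\Delta=H_\theta-H_{\theta^*}$ and $\psi=\rho^{1/2}$. All proofs are given in the Appendix.

\begin{proposition}\label{identity}
Let $u(z)=\rho^z[\Delta,L_z]\rho^{1/2-z}$. Then
\[
g_P(\theta;\Delta)=4\int_0^{1/2}\int_{-\infty}^{\infty}\re\left\{\frac{1}{\sin2\pi(s+it)}\right\}\|u(s+it)\|_F^2\,dt\,ds\ \ge\ 0 .
\]
\end{proposition}

The sign is an instance of the entropy production inequality of \citet{spohn1978}. The identity is a variant, for our filter, of the Fisher information formula of \citet{bergamaschi2025}. We include a direct proof.

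\section{Estimation Via Conditional Scores}\label{estimation}

\subsection{Estimation}

For $\mathcal{A}\subseteq\cP$, let $G_{\mathcal A}(\theta)\in\mathbb{R}^{\cP}$ have $Q$th coordinate $\sum_{P\in\mathcal A}g_P(\theta;Q)$. By linearity,
\begin{equation}\label{inner}
\langle G_{\mathcal A}(\theta),\theta-\theta^*\rangle=\sum_{P\in\mathcal A}g_P(\theta;\Delta)\ge0 .
\end{equation}
The field $G_{\mathcal A}$ need not be the gradient of a convex function, but \eqref{inner} lets us treat it as one. Starting from $\theta^{(1)}=0$, we iterate
\begin{equation}\label{iteration}
\theta^{(l+1)}=\operatorname{proj}_{\Theta_\lambda}\left(\theta^{(l)}-h_l\hat G^{(l)}\right),
\end{equation}
where $\hat G^{(l)}$ estimates $G_{\mathcal A}(\theta^{(l)})$ and $h_l$ is a step size. The Euclidean projection imposes one $\ell_1$ constraint for each node, and is a convex quadratic program of size polynomial in $m$.

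We use \eqref{iteration} in two ways. In Section~\ref{theory}, we take $\mathcal A=\cP$ and spend one fresh copy of $\rho$ on each step. In Section~\ref{local}, we run a separate regression for each set $S$ of $k$ nodes. There $\mathcal A$ is the set $\cP_S$ of strings in $\cP$ supported within $S$, and we keep only the coefficients whose support is $S$. All these regressions share one data set.

\subsection{Tuning}

The parameter $\kappa$ trades bias against variance. Lemma~\ref{lem:filter} shows that $L$ differs from $P$ by $O(\kappa^{1/2})$, while $\|M\|$ is bounded by $(\lambda/\kappa)^{C\lambda}$. For the separate regressions we take $\kappa$ of order $(\epsilon/\lambda)^2$. When all the scores are pooled, the error made by filtering turns out to be proportional to the signal itself. We can then take $\kappa$ to be a constant, which is why the exponents of $p$ and $1/\epsilon$ do not depend on $\lambda$.

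\section{Parameter Recovery in Polynomial Time}\label{theory}

We first turn Proposition~\ref{identity} into a lower bound that does not involve $p$.

\begin{proposition}\label{curvature}
For all $P\in\cP$ and all $\theta\in\Theta_\lambda$ other than $\theta^*$,
\[
g_P(\theta;\Delta)\ge\frac{c\,\|[\Delta,L]\psi\|_F^3}{\lambda\,w(\Delta)} .
\]
\end{proposition}

The next proposition relates the scores to the coefficients.

\begin{proposition}\label{identify}
Let $\theta\in\Theta_\lambda$.

1. If $|Q|=k$ and $S=\supp(Q)$, then
\[
|\theta_Q-\theta^*_Q|\le C\left\{\lambda^2\langle G_{\cP_S}(\theta),\theta-\theta^*\rangle\right\}^{1/3}+C\lambda\kappa^{1/2}.
\]

2. There is a $\kappa_0>0$, depending only on $k$, such that for $\kappa=\kappa_0$,
\[
\langle G_{\cP}(\theta),\theta-\theta^*\rangle\ge\frac{c}{\lambda m^3}\,\|\theta-\theta^*\|_1^2 .
\]
\end{proposition}

Part 2 takes the place of the eigenvalue conditions that are usually assumed in the analysis of neighbourhood selection. It holds on all of $\Theta_\lambda$, so no initial estimate is needed.

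\begin{theorem}\label{thm1}
Suppose that Assumption~\ref{width} holds, and let $\epsilon,\delta\in(0,1/2)$. There is a quantum algorithm that uses
\[
n=\left\lceil\lambda^{C\lambda}\,m^{12}\,\epsilon^{-2}\log(1/\delta)\right\rceil
\]
copies of $\rho$, one at a time, and returns $\hat\theta$ such that $\|\hat\theta-\theta^*\|_2\le\epsilon$ with probability at least $1-\delta$. Its running time is polynomial in $n$, with an absolute exponent.
\end{theorem}

\begin{corollary}\label{cor}
For fixed $k$, every $k$-local Hamiltonian of width $O(\log p/\log\log p)$ can be estimated from its Gibbs state in time polynomial in $p$ and $1/\epsilon$.
\end{corollary}

\begin{remark}
An exponential dependence on $\lambda$ is unavoidable; see \citet{santhanam2012} and \citet{haah2024}. For instance, the Gibbs states of $\lambda\sigma^z_1$ and $(\lambda-1)\sigma^z_1$ are within $e^{-2(\lambda-1)}$ in trace distance, so $\Omega(e^{2\lambda})$ copies are needed to tell them apart. The range of widths in Corollary~\ref{cor} is therefore optimal up to the factor $\log\log p$. We have not tried to optimize the power of $m$.
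\end{remark}

\section{Neighbourhood Recovery With Single-Qubit Measurements}\label{local}

We now turn to the high-dimensional setting, in which $n$ is much smaller than $p$. Each qubit of each copy is measured in the eigenbasis of $\sigma^x$, $\sigma^y$ or $\sigma^z$, chosen independently and uniformly. All further computation is classical.

Part 1 of Proposition~\ref{identify} shows that the scores attached to $S$ control the coefficients on $S$, whether or not the rest of the candidate is accurate. This parallels the result of \citet{chen2014} on partially-specified models, and it prevents sampling errors from accumulating over the nodes.

\begin{theorem}\label{thm2}
Suppose that Assumption~\ref{width} holds, and let $\epsilon,\delta\in(0,1/2)$. There is a constant $C_0$, depending only on $k$, $\lambda$ and $\epsilon$, with the following property. Given the above measurements on $n\ge C_0\log(p/\delta)$ copies, a randomized classical algorithm returns estimates such that, with probability at least $1-\delta$,
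\[
\max_{|Q|=k}|\hat\theta_Q-\theta^*_Q|\le\epsilon .
\]
Its running time is at most $C_0$ times a polynomial in $m$ and $n$, with an absolute exponent.
\end{theorem}

For a pairwise model, Theorem~\ref{thm2} covers all the edge coefficients. If we join two nodes whenever one of their estimated coefficients exceeds $\epsilon$ in absolute value, we select no false edge, and we select every edge that has a coefficient larger than $2\epsilon$ in absolute value.

\begin{remark}
The restriction to $|Q|=k$ is needed even for classical models. Let $H=-\sum_{j\ge2}x_j$ and $U=(p-1)^{-1}\sum_{j\ge2}(x_j-\tanh1)$. Both $H$ and $H+x_1U$ have width at most 2, and their coefficients of $x_1$ differ by $\tanh1$. The Kullback--Leibler divergence of the first model from the second is $\log E(\cosh U)\le E(U^2)\le1/(p-1)$. Estimating that coefficient therefore requires $\Omega(p)$ observations.
\end{remark}

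\section{Discussion}

Bounded width is enough for efficient estimation of a quantum Hamiltonian, as it is for an Ising model. Two gaps remain. First, the exponent in Theorem~\ref{thm1} is of order $\lambda\log\lambda$, whereas the lower bound has exponent of order $\lambda$. Second, our theorems have different strengths. Theorem~\ref{thm1} is efficient in $\epsilon$ and nearly optimal in $\lambda$, but uses polynomially many copies. Theorem~\ref{thm2} uses logarithmically many, but our proof does not bound $C_0$ by a polynomial in $1/\epsilon$. We do not know whether $e^{O(\lambda)}\epsilon^{-O(1)}\log p$ copies suffice, as they do in the classical case.

\appendix
\section{Appendix}

\subsection{Two Preliminary Lemmas}

Let $E_j$ average an operator over conjugation by the four Pauli matrices at node $j$. The maps $E_j$ are commuting contractions in operator norm. Let $D_S=\prod_{j\in S}(\mathrm{Id}-E_j)$, which retains the strings whose support contains $S$. Define the norm
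\[
N(B)=\sum_{0\le|S|\le k}\|D_SB\| .
\]
Then $\|B\|\le N(B)=N(B^\dagger)$, and $N(R)\le(1+|R|)^k$ for every string $R$. We say that an operator has size at most $r$ and mass at most $b$ if it is a linear combination of strings of size at most $r$, with coefficients of $\ell_1$-norm at most $b$.

Part (ii) of the next lemma is a higher-order form of the bound of \citet{lieb1972}. Part (iii) is the standard estimate for nested commutators.

\begin{lemma}\label{lem:local}
Let $\theta\in\Theta_\lambda$, and let $X$ and $X'$ be real linear combinations of $\cP$.

(i) $\|[X,B]\|\le2w(X)N(B)$ and $\|[X,[X',B]]\|\le Cw(X)w(X')N(B)$.

(ii) $N(B_{it})\le e^{\Lambda|t|}N(B)$ for real $t$.

(iii) Let $R$ be a string of size at most $r$. Then $K^aR$ has size at most $r+ak$ and mass at most $(2k\lambda)^ar(r+1)\cdots(r+a-1)$. For $|z|\le1/(4k\lambda)$, the Taylor series of $R_z$ converges in the norm $N$ at a rate that depends only on $k$ and $r$.

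(iv) $N(P_z)\le Ce^{\Lambda|\im z|}$ for $P\in\cP$ and $|\re z|\le1/\Lambda$.
\end{lemma}

\begin{proof}
Let $P$ have support $T$. It commutes with $(\prod_{j\in T}E_j)B$, so telescoping gives
\begin{equation}\label{basic}
\|[P,B]\|\le2\sum_{j\in T}\|D_jB\| .
\end{equation}
Hence $\|[X,B]\|\le2w(X)\sum_j\|D_jB\|$. If $l\notin T$, then $D_l[P,B]=[P,D_lB]$, which has norm at most $2\sum_{j\in T}\|D_{\{j,l\}}B\|$. If $l\in T$, then $\|D_l[P,B]\|\le4\sum_{j\in T}\|D_jB\|$. Summing over $l$ and over the terms of $X'$ gives $\sum_l\|D_l[X',B]\|\le Cw(X')N(B)$, and (i) follows.

For (ii), we may take $t\ge0$. Terms whose support misses $S$ commute with $D_S$, so
\[
\frac{d}{dt}D_SB_{it}=iKD_SB_{it}+i\sum_{P:\,T\cap S\ne\emptyset}\theta_P\left(D_S[P,B_{it}]-[P,D_SB_{it}]\right),
\]
where $T=\supp(P)$. The first term generates an isometry. Also $D_S[P,B]=D_{S\cap T}[P,D_{S\setminus T}B]$, and $D_{S\cap T}$ has norm at most $2^k$. Writing $b_S(t)=\|D_SB_{it}\|$ and using \eqref{basic},
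\[
b_S(t)\le b_S(0)+\int_0^t\sum_{P:\,T\cap S\ne\emptyset}|\theta_P|\Big\{2b_S(v)+2^{k+1}\sum_{j\in T}b_{(S\setminus T)\cup\{j\}}(v)\Big\}dv .
\]
Sum over $|S|\le k$. The set $S'=(S\setminus T)\cup\{j\}$ has at most $k$ elements. Given $S'$, there are at most $k$ choices of $j$, the terms containing $j$ have total weight at most $\lambda$, and there are at most $2^k$ choices of $S\cap T$. The summed integrand is thus at most $(2+2^{2k+1})k\lambda N(B_{iv})\le\Lambda N(B_{iv})$. Gronwall's inequality gives (ii).

Applying $K$ to an operator of size $r$ multiplies its mass by at most $2\lambda r$, and adds at most $k$ to its size. This gives the first claim in (iii). The $a$th Taylor term then has $N$-norm at most $2^{-a}\binom{r+a-1}{a}(1+r+ak)^k$, which is summable. Since $\Lambda\ge4k\lambda$, part (iv) follows by applying (iii) to the real part of $z$ and (ii) to the imaginary part.
\end{proof}

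\begin{lemma}\label{lem:filter}
Let $\theta\in\Theta_\lambda$, $P\in\cP$ and $L=f(K)P$.

(i) $N(L_z-P_z)\le C\kappa^{1/2}$ for $|z|\le1/(2\Lambda)$.

(ii) For $s\in\{0,1/2\}$, we have $L_s=\int a_s(t)P_{it}\,dt$, where $a_s$ depends only on $\Lambda$ and $\kappa$, and
\[
\int|a_s(t)|e^{\Lambda|t|}\,dt\le(\lambda/\kappa)^{C\lambda}.
\]

(iii) $Y=\int\ell(t)(KW)_{it}\,dt$, where $\ell(t)=\pi^{-1}\log\coth(\pi|t|)$.
\end{lemma}

\begin{proof}
For $x>0$, Mellin inversion gives
\[
\frac1{2\pi}\int\Gamma(b+iy)x^{-b-iy}\,dy=
\begin{cases}e^{-x},&b>0,\\ e^{-x}-1,&-1<b<0.\end{cases}
\]
Rotate the contour in Euler's integral through the angle $\pm5/4$, whose cosine exceeds $1/4$. This yields
\begin{equation}\label{gamma}
|\Gamma(b+iy)|\le4^b\,\Gamma(b)\,e^{-5|y|/4}\qquad(b>0).
\end{equation}
Moreover, $|\Gamma(-1/2+iy)|\le2|\Gamma(1/2+iy)|$.

Take $b=-1/2$ for the first term of \eqref{filter} and $b=1/2$ for the second. Then
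\[
L_z-P_z=\frac1{2\pi}\int\left\{\Gamma(-\tfrac12+iy)\kappa^{1/2-iy}P_{z+(1/2-iy)/\Lambda}-\Gamma(\tfrac12+iy)\kappa^{1/2+iy}P_{z-(1/2+iy)/\Lambda}\right\}dy .
\]
By Lemma~\ref{lem:local}(iv), both operators in the integrand have $N$-norm at most $Ce^{|y|}$. This proves (i).

For (ii), let $F(\zeta)=\Gamma(\zeta)(\kappa^{-\zeta}-\kappa^\zeta)$, which is holomorphic for $\re\zeta>-1$. For every $b\ge0$,
\[
f(\nu)=\frac1{2\pi}\int F(b+iy)e^{-(b+iy)\nu/\Lambda}\,dy .
\]
Taking $b=\Lambda s$ gives the representation, with $a_s(t)=\Lambda F(\Lambda s-i\Lambda t)/(2\pi)$. The bound follows from \eqref{gamma}, because
\[
|F(iy)|\le2\log(1/\kappa)|\Gamma(1+iy)|,\qquad|F(\Lambda/2+iy)|\le2\kappa^{-\Lambda/2}|\Gamma(\Lambda/2+iy)| .
\]

Part (iii) is the formula $\int\ell(t)e^{it\nu}dt=\tanh(\nu/4)/\nu$. It follows by integration by parts from $\int_0^\infty\sin(\nu t)/\sinh(2\pi t)\,dt=\tanh(\nu/4)/4$.
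\end{proof}

\subsection{A Proof for Proposition~\ref{identity}}

\begin{proof}
Decompose $L=\sum_\nu L^\nu$, where $KL^\nu=\nu L^\nu$. For a pair $(\mu,\nu)$, write $d=\nu-\mu$ and $\tau=\tanh(d/4)$. We first claim that
\begin{equation}\label{freq}
g_P(\theta;X)=\re\sum_{\mu,\nu}(1-\tau)\tr\left\{[X,L^\mu]^\dagger(e^\nu\rho L^\nu-L^\nu\rho)\right\}.
\end{equation}
Since $(1-\tau)e^\nu=(1+\tau)e^{(\mu+\nu)/2}$, the sum equals
\[
\sum_{\mu,\nu}(1+\tau)e^{(\mu+\nu)/2}\tr\{\rho(L^\nu L^{\mu\dagger}X-L^\nu XL^{\mu\dagger})\}
+\sum_{\mu,\nu}(1-\tau)\tr\{\rho(XL^{\mu\dagger}L^\nu-L^{\mu\dagger}XL^\nu)\}.
\]
In the two terms with $X$ in the middle, exchanging $\mu$ and $\nu$ conjugates the trace and negates $\tau$. Their $\tau$ parts are thus purely imaginary. In the other two terms, $L^\nu L^{\mu\dagger}$ and $L^{\mu\dagger}L^\nu$ are eigenvectors of $K$ with eigenvalue $d$, so $\tau$ acts as $\tanh(K/4)$. This map sends Hermitian operators to anti-Hermitian ones, and $\re\tr(\rho BX)=\re\tr(\rho XB^\dagger)$. The real part of the sum is therefore
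\[
\re\tr\{\rho(XW-L^\dagger XL-MXM^\dagger-XY)\}.
\]
As $\re\tr(\rho XY)=\tr(\rho[X,Y])/2$, this is \eqref{score}, and \eqref{freq} follows.

The derivative of $e^{v\nu}\rho^vL^\nu\rho^{1-v}$ with respect to $v$ is $e^{v\nu}\rho^v[\Delta,L^\nu]\rho^{1-v}$. Integrating over $[0,1]$ and substituting in \eqref{freq},
\[
g_P(\theta;\Delta)=\int_0^1\re\sum_{\mu,\nu}(1-\tau)e^{v\nu}\Phi_v(\mu,\nu)\,dv,\qquad
\Phi_v(\mu,\nu)=\tr\left([\Delta,L^\mu]^\dagger\rho^v[\Delta,L^\nu]\rho^{1-v}\right).
\]
The kernel $\Phi_v$ is Hermitian, so taking the real part symmetrizes its coefficient in $\mu$ and $\nu$. With $v=2s$, we get
\begin{equation}\label{symm}
g_P(\theta;\Delta)=2\int_0^{1/2}\sum_{\mu,\nu}e^{s(\mu+\nu)}\,\frac{\cosh\{(s-1/4)d\}}{\cosh(d/4)}\,\Phi_{2s}(\mu,\nu)\,ds .
\end{equation}

For $0<s<1/2$,
\[
\int\frac{2e^{itd}}{\sin2\pi(s+it)}\,dt=\frac{e^{-(s-1/4)d}}{\cosh(d/4)} .
\]
At $s=1/4$ this is the Fourier transform of $2/\cosh(2\pi t)$, and the other cases follow by shifting the contour. Conjugating $\sin2\pi(s+it)$ replaces $t$ by $-t$. Hence the ratio of hyperbolic cosines in \eqref{symm} equals $\int2\re\{1/\sin2\pi(s+it)\}e^{itd}\,dt$. Finally,
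\[
\sum_{\mu,\nu}e^{s(\mu+\nu)+itd}\,\Phi_{2s}(\mu,\nu)=\|u(s+it)\|_F^2 ,
\]
which proves the identity. The weight equals $\sin(2\pi s)\cosh(2\pi t)/|\sin2\pi(s+it)|^2$, which is positive.
\end{proof}

\subsection{A Proof for Proposition~\ref{curvature}}

\begin{proof}
Lemmas~\ref{lem:local}(iv) and \ref{lem:filter}(i) give $N(L_z)\le C$ for $|z|\le1/(2\Lambda)$. By Cauchy's estimate, $N(KL_z)\le C\Lambda$ for $|z|\le1/(4\Lambda)$. Now
\[
u'(z)=\rho^z\left([\Delta,KL_z]-[H_{\theta^*},[\Delta,L_z]]\right)\rho^{1/2-z},
\]
and H\"older's inequality gives $\|\rho^zB\rho^{1/2-z}\|_F\le\|B\|$ for $0\le\re z\le1/2$. Let $a=\|u(0)\|_F=\|[\Delta,L]\psi\|_F$. By Lemma~\ref{lem:local}(i), there is a $C_1$ depending only on $k$ such that
\[
a\le C_1w(\Delta)/2,\qquad\|u'(z)\|_F\le C_1\Lambda w(\Delta)\quad\text{for }\re z\ge0,\ |z|\le1/(4\Lambda).
\]
Put $r=a/\{2C_1\Lambda w(\Delta)\}$, so that $r\le1/(4\Lambda)$. On the sector $|z|\le r$, $|\arg z|\le\pi/4$, we have $\|u(z)\|_F\ge a/2$ and $\re(1/\sin2\pi z)\ge c/|z|$. Restricting the integral in Proposition~\ref{identity} to this sector gives $g_P(\theta;\Delta)\ge ca^2r$, as required.
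\end{proof}

\subsection{A Proof for Proposition~\ref{identify}}

\begin{proof}
For strings $Q$ and $R$, write $Q\preceq R$ if $R$ agrees with $Q$ on $\supp(Q)$. Let $\Pi_Q$ be the linear map that retains the strings $R\succeq Q$ and deletes the rest. If $Q\in\cP$ has support $S$, then
\[
\Pi_Q(B)=4^{-|S|}\sum_{P\in\cP_S\cup\{I\}}\chi(P)\,PBP,
\]
where $\chi(P)$ is $1$ if $P$ commutes with $Q$ and $-1$ otherwise. We have $\Pi_Q=\Pi_QD_S$, the signs $\chi(P)$ sum to zero, and $P\Delta P-\Delta=P[\Delta,P]$. Therefore
\begin{equation}\label{twirl}
\|\Pi_Q(B)\|\le\|D_SB\|,\qquad\|\Pi_Q(\Delta)\psi\|_F\le\max_{P\in\cP_S}\|[\Delta,P]\psi\|_F .
\end{equation}

If $|Q|=k$, then $\Pi_Q(\Delta)=(\theta_Q-\theta_Q^*)Q$, and $\|Q\psi\|_F=1$. Lemmas~\ref{lem:local}(i) and \ref{lem:filter}(i), together with $w(\Delta)\le2\lambda$, give $\|[\Delta,P-L]\|\le C\lambda\kappa^{1/2}$. Part 1 now follows from \eqref{twirl}, Proposition~\ref{curvature}, and the fact that every term in \eqref{inner} is non-negative.

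For part 2, let $V=\max_{P\in\cP}\|[\Delta,P]\psi\|_F$. The key inequality is
\begin{equation}\label{key}
\|[\Delta,B]\psi\|_F\le6^k\,N(B)\,V\qquad\text{for every operator }B .
\end{equation}
To prove it, we move $\Delta$ to the right of $B$. For a string $Q$, let $Q_j$ be its factor at node $j$, let $\operatorname{Ad}Q_j$ denote conjugation by $Q_j$, and define
\[
\Delta^Q=\prod_{j\in\supp(Q)}(\operatorname{Ad}Q_j-\mathrm{Id})\,\Delta .
\]
If $|Q|>k$, then every term of $\Delta$ misses a node of $Q$, so $\Delta^Q=0$. For any string $R$, expanding $\prod_j\{\mathrm{Id}+(\operatorname{Ad}R_j-\mathrm{Id})\}$ gives
\[
[\Delta,R]=R(R\Delta R-\Delta)=\sum_{Q\in\cP:\,Q\preceq R}R\,\Delta^Q .
\]
By linearity, $[\Delta,B]=\sum_{Q\in\cP}\Pi_Q(B)\,\Delta^Q$. Next, for $Q\in\cP$,
\[
\Delta^Q=\sum_{I\ne P\preceq Q}(-1)^{|Q|-|P|}P[\Delta,P],
\]
so $\|\Delta^Q\psi\|_F\le2^kV$. At most $3^k$ strings in $\cP$ share a support, so \eqref{key} follows from the first bound in \eqref{twirl}.

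By Lemma~\ref{lem:filter}(i), we can choose $\kappa_0$ so that $6^kN(P-L)\le1/2$ for every $P\in\cP$. Let $P$ attain the maximum $V$. Applying \eqref{key} to $B=P-L$ gives $\|[\Delta,L]\psi\|_F\ge V/2$. By Propositions~\ref{identity} and \ref{curvature},
\begin{equation}\label{cube}
\langle G_{\cP}(\theta),\theta-\theta^*\rangle\ge\frac{cV^3}{\lambda\,w(\Delta)} .
\end{equation}
Finally, M\"obius inversion gives
\[
(\theta_Q-\theta^*_Q)Q=\sum_{R\in\cP:\,R\succeq Q}(-1)^{|R|-|Q|}\,\Pi_R(\Delta).
\]
Multiply by $\psi$, apply \eqref{twirl}, and sum over $Q$. Each $R$ occurs at most $2^k$ times, so
\[
w(\Delta)\le\|\theta-\theta^*\|_1\le2^kmV .
\]
Substituting in \eqref{cube} proves part 2.
\end{proof}

\subsection{A Proof for Theorem~\ref{thm1}}

\begin{proof}
Take $\kappa=\kappa_0$ and $\mathcal A=\cP$. By Proposition~\ref{identify},
\begin{equation}\label{strong}
\langle G_{\cP}(\theta),\theta-\theta^*\rangle\ge\gamma\|\theta-\theta^*\|_2^2\quad(\theta\in\Theta_\lambda),\qquad\gamma=c/(\lambda m^3).
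\end{equation}

We first estimate $G_\cP(\theta)$ from one copy of $\rho$. Substitute Lemma~\ref{lem:filter}(ii) and (iii) into \eqref{score}, and write $KW=\sum_R\theta_R[R,W]$. This gives
\[
g_P(\theta;Q)=\re\int\tr(\rho U)\,d\omega(U),
\]
where each $U$ is a product of at most four unitaries of the form $R_{it}$ with $R\in\cP$, and $\omega$ is an explicit complex measure. Since $\|\theta\|_1\le p\lambda$ and $p\le m$, its total variation is $\|\omega\|\le m\lambda^{C\lambda}$.

Draw $(P,Q)$ uniformly from $\cP^2$ and $U$ from $|\omega|/\|\omega\|$, and let $e^{i\phi}$ be the phase of $\omega$ at $U$. The Hadamard test on one copy of $\rho$ returns $\xi\in\{-1,1\}$ with mean $\re\{e^{i\phi}\tr(\rho U)\}$. Let $\hat G$ have $Q$th coordinate $m^2\|\omega\|\xi$, and all other coordinates zero. Then $\hat G$ is unbiased for $G_\cP(\theta)$, and $\|\hat G\|_2\le A$, where $A=m^3\lambda^{C\lambda}$.

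We implement this procedure with a bias of Euclidean norm at most $b=\gamma\epsilon/4$. The functions $a_0$, $a_{1/2}$ and $\ell$ have exponential tails, so all times can be truncated at $C\log(A/b)$. Rounding the times to a grid of mesh $\tau$ changes $U$ by at most $Cp\lambda\tau$. The product formula implements $e^{itH_\theta}$ to accuracy $\tau$ with a number of gates polynomial in $m$, $\lambda$, $|t|$ and $1/\tau$ \citep{lloyd1996}. It suffices to take $1/\tau$ polynomial in $A/b$. Each step therefore takes time polynomial in $A/b$.

The remainder is the standard analysis of stochastic approximation \citep{nemirovski2009}. Let $d_l=E\|\theta^{(l)}-\theta^*\|_2^2$. Projection does not increase the distance to $\theta^*$, so \eqref{strong} gives
\[
d_{l+1}\le d_l-2h_l(\gamma d_l-bd_l^{1/2})+h_l^2A^2\le(1-\gamma h_l)d_l+h_lb^2/\gamma+h_l^2A^2 .
\]
We round each iterate towards zero, which keeps it in $\Theta_\lambda$. With $O(\log n)$ bits, this adds at most $h_l^2A^2$ to the right-hand side, and we absorb it by doubling $A$. With $h_l=2/\{\gamma(l+1)\}$,
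\[
l(l+1)d_{l+1}\le(l-1)l\,d_l+2lb^2/\gamma^2+4A^2/\gamma^2 .
\]
Summing over $l\le T$ yields $d_{T+1}\le b^2/\gamma^2+4A^2/(\gamma^2T)$. This is at most $\epsilon^2/8$ for
\[
T=\lceil64A^2/(\gamma\epsilon)^2\rceil\le\lambda^{C\lambda}m^{12}\epsilon^{-2}.
\]
By Markov's inequality, the last iterate is within $\epsilon$ of $\theta^*$ with probability at least $7/8$.

Repeat the procedure $O\{\log(1/\delta)\}$ times. With probability at least $1-\delta$, more than half of the outputs are within $\epsilon$ of $\theta^*$. Return an output that is within $2\epsilon$ of more than half of the outputs. On this event one exists, and its error is at most $3\epsilon$. Replacing $\epsilon$ by $\epsilon/3$ completes the proof.
\end{proof}

\subsection{A Proof for Theorem~\ref{thm2}}

In this subsection, a quantity is called bounded if it has a bound that does not depend on $p$, $P$, $\theta$ or $\theta^*$. We first replace the score by an expression that involves only strings of bounded size.

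\begin{lemma}\label{lem:poly}
For every $\eta>0$, there are finitely many complex numbers $\alpha_{ab}$ and $\alpha'_{ab}$, depending only on $k$, $\lambda$, $\kappa$ and $\eta$, such that the operator
\[
O_P(\theta;X)=\sum_{a,b}\left\{\alpha_{ab}[X,K^aP]K^bP+\alpha'_{ab}[X,(K^aP)(K^bP)]\right\}
\]
satisfies $|\re\tr\{\rho\,O_P(\theta;\Delta)\}-g_P(\theta;\Delta)|\le\eta$ for all $P\in\cP$ and all $\theta,\theta^*\in\Theta_\lambda$.
\end{lemma}

\begin{proof}
We claim that, given $r$, $t_0$ and $\eta'>0$, there are polynomials $q_t$ of a common degree, with coefficients continuous in $t$, such that
\begin{equation}\label{approx}
N\{R_{it}-q_t(K)R\}\le\eta'\qquad(|t|\le t_0,\ |R|\le r,\ \theta\in\Theta_\lambda).
\end{equation}
Write $e^{itK}$ as a product of $J=\lceil4k\lambda t_0\rceil$ equal factors, and replace them in turn by Taylor polynomials. After any number of replacements, the operator reached so far has bounded size and mass. By Lemma~\ref{lem:local}(iii), we can choose the next degree so that the next replacement costs at most $\eta'e^{-\Lambda t_0}/J$ in the norm $N$. By Lemma~\ref{lem:local}(ii), the remaining exact factors enlarge this error by at most $e^{\Lambda t_0}$. This proves \eqref{approx}, with polynomials that do not depend on $p$.

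Now fix a small $\eta'$. Truncate the integrals in Lemma~\ref{lem:filter}(ii) at a large $t_0$, and apply \eqref{approx} with a sufficiently small tolerance. The discarded tails are uniformly small in the norm $N$, because $|a_s(t)|e^{\Lambda|t|}$ is integrable. We obtain $\tilde L$ and $\tilde M$, each a fixed polynomial in $K$ applied to $P$, with $N(L-\tilde L)\le\eta'$ and $N(M-\tilde M)\le\eta'$. Also $N(L)$ and $N(M)$ are bounded. By Lemma~\ref{lem:local}(i), substituting $\tilde L$ and $\tilde M$ in the first two terms of $g_P(\theta;\Delta)$ changes them by $O(\eta')$. Here and below, the implied constant depends only on $k$, $\lambda$ and $\kappa$.

The third term needs a different argument, since $\ell$ decays more slowly than $e^{-\Lambda|t|}$. Because $\rho$ commutes with $H_{\theta^*}$, we have $\tr(\rho[\Delta,B])=\tr(\rho\,KB)$ for every $B$. It is therefore enough to approximate
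\[
KY=\int\ell(t)(K^2W)_{it}\,dt
\]
in operator norm, for which $e^{itK}$ is an isometry. Let $\tilde W=\tilde L^\dagger\tilde L+\tilde M\tilde M^\dagger$. The Leibniz rule and Lemma~\ref{lem:local}(i) give $\|K^2(W-\tilde W)\|=O(\eta')$. The operator $K^2\tilde W$ has bounded size and mass. Truncating the integral and applying \eqref{approx} once more, we find a polynomial $q$ with $\|KY-q(K)K^2\tilde W\|=O(\eta')$. Thus replacing $Y$ by $q(K)K\tilde W$ changes the third term by $O(\eta')$.

The Leibniz rule and the relation $(K^aP)^\dagger=(-1)^aK^aP$ put the resulting expression in the stated form. It remains to take $\eta'$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
With $C$ as in part 1 of Proposition~\ref{identify}, choose $\kappa$ and $\eta$ so that
\[
C\lambda\kappa^{1/2}\le\epsilon/2,\qquad C(4\lambda^2\eta)^{1/3}\le\epsilon/2 .
\]
Apply Lemma~\ref{lem:poly} with tolerance $4^{-k}\eta$. For a string $R$, the commutator $[X,R]$ has mass at most $2w(X)|R|$. Hence there are bounded $r$ and $b_0$ such that $O_P(\theta;X)$ has size at most $r$ and mass at most $b_0$ whenever $w(X)\le2\lambda$.

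We estimate $\tr(\rho R)$ for $|R|\le r$ as in \citet{huang2020}. For each copy, record $3^{|R|}$ times the product of the outcomes on $\supp(R)$ if the chosen bases agree with $R$ there, and record zero otherwise. Let $\hat e(R)$ be the average over the copies, which is unbiased. There are at most $(3p+1)^r$ such strings. By Hoeffding's inequality, if $C_0$ is large enough, then with probability at least $1-\delta/2$,
\[
|\hat e(R)-\tr(\rho R)|\le4^{-k}\eta/b_0\qquad(|R|\le r).
\]
Assume this event. Extend $\hat e$ linearly, and let $\tilde G_S(\theta)$ have $Q$th coordinate $\sum_{P\in\cP_S}\re\hat e\{O_P(\theta;Q)\}$. Since $O_P$ is linear in $X$,
\begin{equation}\label{uniform}
|\langle\tilde G_S(\theta)-G_{\cP_S}(\theta),\theta-\theta^*\rangle|\le2\eta
\end{equation}
for all sets $S$ of $k$ nodes and all $\theta\in\Theta_\lambda$. The same data can therefore be used for any number of steps.

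Expanding $O_P$ in full could take time of order $p^r$, so we evaluate $\tilde G_S$ by sampling. Given a string $R$, let $Z\le\lambda|R|$ be the sum of $|\theta_{P'}|$ over the $P'\in\cP$ whose support meets that of $R$. If $Z=0$, then $KR=0$. Otherwise, draw such a $P'$ with probability $|\theta_{P'}|/Z$. Then $Z\operatorname{sgn}(\theta_{P'})[P',R]$ is a multiple of a single string, and its mean is $KR$. Iterating, with independent draws for $K^aP$ and $K^bP$, gives an unbiased estimate of each coordinate of $\tilde G_S(\theta)$. Its absolute value is at most a bounded number $b_1$.

For each $S$, run \eqref{iteration} with step size $h=\eta/(b_1^2m)$ for $T=\lceil p^2\lambda^2/(h\eta)\rceil$ steps. At each step, let $\hat G^{(l)}$ be an average of fresh draws. By Hoeffding's inequality, a bounded multiple of $p^2\log(mT/\delta)$ draws per coordinate suffices to make every coordinate accurate to $\eta/(2p\lambda)$, for all $S$ and $l$, with probability at least $1-\delta/2$. Since $\|\theta^{(l)}-\theta^*\|_1\le2p\lambda$, this adds at most $\eta$ to the error in \eqref{uniform}. The total running time is as stated.

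Telescoping the squared distances to $\theta^*$, as in \citet{zinkevich2003}, gives
\[
\frac1T\sum_{l=1}^T\langle\hat G^{(l)},\theta^{(l)}-\theta^*\rangle\le\frac{\|\theta^*\|_2^2}{2hT}+\frac{hb_1^2m}{2}\le\eta .
\]
The average of $\langle G_{\cP_S}(\theta^{(l)}),\theta^{(l)}-\theta^*\rangle$ is therefore at most $4\eta$. For each $Q$ with support $S$, let $\hat\theta_Q=T^{-1}\sum_l\theta^{(l)}_Q$. Part 1 of Proposition~\ref{identify} and the concavity of the cube root give
\[
|\hat\theta_Q-\theta_Q^*|\le C(4\lambda^2\eta)^{1/3}+C\lambda\kappa^{1/2}\le\epsilon .\qedhere
\]
\end{proof}

\end{document}
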